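# Large data decay of Yang–Mills fields with arbitrary charge on Minkowski space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth Yang–Mills field on four-dimensional Minkowski space decays if its initial curvature is $O(r^{-2})$, with matching bounds on four derivatives. The gauge group is any compact Lie group, and no smallness or symmetry is assumed, so the data may carry arbitrary non-abelian charge. The curvature decays like $t^{-1}$ uniformly in space and like $t^{-2}$ in timelike directions, and both rates are optimal. The solution has a radiation field, which carries all of its energy. The main step is a compactness property of the nonlinear terms in a lightcone representation formula. It replaces Grönwall's inequality in the argument of Eardley and Moncrief.

## 1 Introduction

Smooth Yang–Mills fields on Minkowski space have been known to exist for all time since the work of Eardley and Moncrief [5]; see also [4, 8, 9]. Their long-time behaviour is less well understood. Glassey and Strauss [7] proved decay of the local energy. Pointwise decay was obtained by conformal compactification [1, 2, 3] and, in spherical symmetry, by Georgiev and Schirmer [6]. Taujanskas [15] localized the Eardley–Moncrief estimates, transported them conformally, and deduced decay rates for large Yang–Mills–Higgs fields.

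The conformal method cannot handle general charged fields, a limitation noted at the end of [15]. A charge produces a tail $F\sim r^{-2}$, which becomes singular at spatial infinity after compactification. Small data with charge were considered by Shu [14]. For the abelian Maxwell–Klein–Gordon system the problem was solved by Lindblad and Sterbenz [11] for small data and by Yang and Yu [19] for large data. In that setting one subtracts an explicit Coulomb field, and the remainder is small far from the origin.

For large non-abelian fields, the strongest result we know is due to Wei, Yang and Yu [18, Theorem 1.4]. They prove pointwise decay when
$$\sum_{k\le2}\int(1+r)^{\gamma_1+2k}|\mathbf D^kF|^2<\infty\qquad\text{for some }\gamma_1\in(1,2).$$
This hypothesis excludes charge, and their rate along outgoing null cones is slower than $r^{-1/2}$. They point out that the charged problem is understood only for special solutions, and that non-abelian charges may affect the asymptotics in the whole spacetime.

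The obstacle is that an $r^{-2}$ tail is invariant under scaling. In natural units the field is equally large on every dyadic scale. The Eardley–Moncrief argument bounds $F(p)$ by an integral of $\sup|F|$ against the energy flux through the past lightcone of $p$. Grönwall's inequality then loses a large factor on each scale, and hence a large power of $t$.

In this article we solve the large data problem with charge for the pure Yang–Mills equations. We assume only that $\mathbf D^kF=O(r^{-2-k})$ initially, in the mean square sense, for $k\le4$. With $u=t-r$ and $v=t+r$, we show that the null components of the curvature obey
$$|\alpha|\lesssim\frac1{\langle v\rangle^{2}},\qquad |\rho|+|\sigma|\lesssim\frac1{\langle u\rangle^{1/2}\langle v\rangle^{3/2}},\qquad|\underline\alpha|\lesssim\frac{1+\mathbf 1_{u\ge1}\log\min(u,v/u)}{\langle u\rangle\langle v\rangle}.$$
It follows that all of the energy escapes through null infinity. The precise statements are Theorem 7.1 and Corollary 7.2. Higgs fields are not treated here.

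From [5] we take the use of lightcone integrals in the Cronström gauge; see [10] for a gauge invariant version. From [15] we take the conformal transport of estimates on a single cone. Weighted fluxes through past cones are also central in [18]. Our representation formula is a nonlinear version of the Kirchhoff–d'Adhémar formula of Newman and Penrose [12, 13]. There are three further ingredients.

1. On a lightcone, the energy flux alone confines the connection to a compact set, and the worst quadratic term in the formula is a Jacobian. The nonlinear error is therefore at most $\varepsilon\sup|F|+C_\varepsilon$, however large the flux.
2. Limits of boosted solutions at null infinity in which $\rho$ and $\sigma$ vanish are flat, by a Liouville argument. This turns boundedness into decay.
3. The past of a point near null infinity meets the cone $\{t=r\}$ in a narrow region. This gives scale invariant energy bounds in $\{t>r\}$, although the corresponding global weighted energies may be infinite.

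Sections 2 and 3 contain the equations and notation. Section 4 proves the estimates on a single lightcone. We apply them to $\{r>t\}$ in Section 5 and to $\{t>r\}$ in Section 6, and collect the asymptotics in Section 7.

## 2 The Yang–Mills Equations

Let $\mathrm G$ be a compact matrix Lie group, and let $\langle\cdot,\cdot\rangle$ be an $\mathrm{Ad}$-invariant scalar product on its Lie algebra $\mathfrak g$. The Minkowski metric $\eta$ has signature $(+,-,-,-)$. For a $\mathfrak g$-valued $1$-form $A$, put $\mathrm D_a=\nabla_a+[A_a,\cdot\,]$ and $F_{ab}=\nabla_aA_b-\nabla_bA_a+[A_a,A_b]$. The equations
$$\mathrm D^aF_{ab}=0,\qquad \mathrm D_{[a}F_{bc]}=0\tag{2.1}$$
are conformally invariant. Smooth data $(\mathbf A,\mathbf E)$ on $\{t=0\}$ satisfying $\mathbf D^i\mathbf E_i=0$ have a smooth global development [4, 5, 8]. Here $\mathbf D$ is the spatial covariant derivative. All solutions below are smooth, and we work in $t\ge0$.

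The stress-energy tensor
$$\mathbf T_{ab}=-\langle F_{ac},F_b{}^c\rangle+\tfrac14\eta_{ab}\langle F_{cd},F^{cd}\rangle$$
is trace-free, divergence-free, and non-negative on pairs of future causal vectors. By the *$X$-flux* through an achronal hypersurface we mean the flux of $\mathbf T_{ab}X^b$. We write $X\preceq X'$ if $X'-X$ is future causal or zero. Fluxes are monotone in this order.

Our hypothesis on the data is that, for some $M<\infty$,
$$\int_{r\ge\varrho}|\mathbf D^kF(0,\cdot)|^2\,\mathrm d^3x\le M^2(1+\varrho)^{-2k-1}\qquad(0\le k\le4,\ \varrho\ge0).\tag{2.2}$$
Until Section 7 we use only its scale invariant consequence
$$\int_{r\ge\varrho}|\mathbf D^kF(0,\cdot)|^2\,\mathrm d^3x\le M^2\varrho^{-2k-1}\qquad(0\le k\le4,\ \varrho>0).\tag{2.3}$$
The Kato and Sobolev inequalities, together with (2.1), then give
$$|F|+r|\mathrm DF|\le CMr^{-2}\quad\text{at }t=0.\tag{2.4}$$

**Remark 2.1.** Condition (2.2) holds if $\partial^k\mathbf A=O(r^{-1-k})$ for $k\le5$ and $\partial^k\mathbf E=O(r^{-2-k})$ for $k\le4$. The tails may be electric or magnetic, may depend on angle, and need not commute.

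For a concrete example, take $\mathbf A$ compactly supported and $\xi\in\mathfrak g$. Minimize $\int|\mathbf D\varphi|^2$ over $\xi+\dot H^1$ and put $\mathbf E=\mathbf D\varphi$. The constraint holds, and $\varphi$ is harmonic near infinity. The charge $\mathfrak q=\lim_{r\to\infty}\int_{\mathbb S^2}\mathbf E_r\,r^2\mathrm d\omega$ satisfies $\langle\mathfrak q,\xi\rangle=\int|\mathbf E|^2$. Unless $\xi$ extends to a parallel section, scaling $\xi$ makes $\mathfrak q$ as large as we please.

## 3 Conventions and Notation

Put $u=t-r$, $v=t+r$ and $\langle u\rangle=(1+u^2)^{1/2}$. With $e_1,e_2$ orthonormal and tangent to the spheres, set
$$\alpha_A=2F(\partial_v,e_A),\quad\underline\alpha_A=2F(\partial_u,e_A),\quad\rho=2F(\partial_u,\partial_v),\quad\sigma=F(e_1,e_2).$$

In a stereographic coordinate $\zeta$ the unit sphere has metric $2\gamma\,\mathrm d\zeta\,\mathrm d\bar\zeta$, where $\gamma=2(1+|\zeta|^2)^{-2}$. We abbreviate $\partial=\partial_\zeta$ and extend $\langle\cdot,\cdot\rangle$ complex bilinearly. Quantities with indices $\zeta,\bar\zeta$ are regarded as tensors on the unit sphere and measured in its metric. We write $\oint$ for integration over that sphere and $\|\cdot\|_p$ for the $L^p$ norm there.

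With $\chi=2r^2F_{uv}+\gamma^{-1}F_{\zeta\bar\zeta}$, the equations (2.1) read
$$\begin{aligned}\mathrm D_uF_{v\zeta}&=-\tfrac1{4r^2}\mathrm D_\zeta\chi,&\mathrm D_v\chi&=-2\gamma^{-1}\mathrm D_{\bar\zeta}F_{v\zeta},\\ \mathrm D_vF_{u\bar\zeta}&=\tfrac1{4r^2}\mathrm D_{\bar\zeta}\chi,&\mathrm D_u\chi&=2\gamma^{-1}\mathrm D_\zeta F_{u\bar\zeta}.\end{aligned}\tag{3.1}$$
Here $\mathrm D$ acts on coordinate components as on scalars.

We call $\{u<0\}$ the *exterior* and $\{u>0\}$ the *interior*. In both regions define
$$R=|uv|^{1/2},\quad\tau=\tfrac12\log\frac v{|u|},\quad\Gamma=\cosh\tau,\quad X=|u|\partial_u+v\partial_v,\quad f=R\,\mathbf T(X,X)^{1/2}.$$
Then $\eta(X,X)=R^2$. The function $f$ is gauge and scale invariant, and
$$\Gamma f\simeq v^2|\alpha|+|u|^{1/2}v^{3/2}(|\rho|+|\sigma|)+|u|v|\underline\alpha|.\tag{3.2}$$
In particular, $\Gamma f$ is bounded on bounded sets for any one solution.

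For a future unit timelike vector $U$ we put $|F|_U^2=\mathbf T(U,U)$, with associated scalar product $\langle\cdot,\cdot\rangle_U$. Let $\ell,n$ be future null vectors with $\eta(\ell,n)=2$. Suppose the part of $U$ orthogonal to both has length at most $1$, and put $\mu=\eta(U,\ell)$. Then $1\le\mu\,\eta(U,n)\le2$, so $U$ differs from $\frac12(\mu n+\mu^{-1}\ell)$ by a bounded boost. Hence
$$\begin{aligned}\mathbf T(U,U)&\simeq\mu^2\mathbf T(n,n)+\mathbf T(n,\ell)+\mu^{-2}\mathbf T(\ell,\ell),\\ \mathbf T(U,\ell)&\simeq\mu\mathbf T(n,\ell)+\mu^{-1}\mathbf T(\ell,\ell).\end{aligned}\tag{3.3}$$

We fix the numbers
$$b=\tfrac{31}{32},\qquad\kappa=\tfrac14(1-b),$$
and write $\hat s=s/(1+s)$. Constants may always depend on $\mathrm G$. From Section 5 onwards they may also depend on $M$, unless we say otherwise.

## 4 Localized $L^\infty$ Estimates on a Lightcone

### 4.1 Truncated Cones

**Definition 4.1.** Let $p$ be a point and let $U,V$ be future timelike vectors with $\eta(U,U)=1$. For $\omega$ in the unit sphere of $U^\perp$ put $\ell=U-\omega$. The *truncated cone* $(p,U,V)$ consists of $p$ and the points
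$$q(s,\omega)=p-\lambda\ell,\qquad\lambda^{-1}=s+\eta(V,\ell),\qquad 0\le s<\infty.$$

The base is at $s=0$, the vertex is at $s=\infty$, and $\partial_s=\lambda^2\ell$. The cuts $\{s=\text{const}\}$ carry $\lambda^2$ times the round metric. Let $n$ be their null normal with $\eta(\ell,n)=2$, and let $\theta$ be the expansion along $n$.

On the cone we use the Cronström gauge, defined by parallel transport from $p$ along the generators. With $\zeta$ a stereographic coordinate for $\omega$, define
$$a=A(\partial_\zeta),\qquad\psi=\tfrac12F(n,\partial_\zeta),\qquad\chi=\tfrac12F(\partial_s,n)+\gamma^{-1}F(\partial_\zeta,\partial_{\bar\zeta}),$$
$$W=\tfrac14\Big((\mathrm D_nF)(n,\partial_\zeta)+\tfrac32\theta F(n,\partial_\zeta)\Big).$$
Since $\partial_sa=F(\partial_s,\partial_\zeta)$, we have
$$|\psi|^2\simeq\lambda^2\mathbf T(n,n),\qquad|\chi|^2\simeq\lambda^4\mathbf T(n,\ell),\qquad|\partial_sa|^2\simeq\lambda^6\mathbf T(\ell,\ell).\tag{4.1}$$
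The $X$-flux through the cone is $\int\oint\lambda^4\mathbf T(X,\ell)\,\mathrm ds$. We also put
$$a^*(s)=\int_s^\infty|\partial_sa|,\qquad P(s)=\gamma^{-1}\int_s^\infty[\bar a,\partial_sa],$$
so that $|a|\le a^*$ and $|P|\lesssim(a^*)^2$.

### 4.2 The Integral Representation

Let $F'$ be a $\mathfrak g$-valued $2$-form at $p$ with $|F'|_U\le1$, and set
$$Y=\gamma^{-1}F'(U+\omega,\bar\partial\omega).$$
Up to sign this is $\gamma^{-1}\bar\partial\big((\mathbf E'\pm i\mathbf B')\cdot\omega\big)$, so $Y\partial_\zeta$ is a holomorphic vector field on the sphere. Write $\operatorname{div}Y=\gamma^{-1}\partial(\gamma Y)$ and
$$Q=\gamma^{-1}\big[\bar a,\operatorname{div}Y+[a,Y]\big]+[P,Y].$$
Then $|Q|\lesssim a^*+(a^*)^2$.

**Lemma 4.2.** *On every truncated cone,*
$$\partial_s\psi=-\tfrac12\big(\partial\chi+[a,\chi]\big),\qquad\gamma^{-1}\bar\partial a=\tfrac12\bar\chi+P.\tag{4.2}$$
*Moreover, for an absolute constant $c_0>0$,*
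$$c_0\langle F(p),F'\rangle_U=\operatorname{Re}\oint\langle W(0),Y\rangle+\operatorname{Re}\int_0^\infty\!\!\oint\Big(\langle[\chi,\psi],Y\rangle+\langle\psi,Q\rangle\Big)\mathrm ds.\tag{4.3}$$

*Proof.* We first reduce to $V=U$. Take $p$ as origin, put $V'=\frac12(V-U)$, and apply the special conformal map
$$w\longmapsto\frac{w+\eta(w,w)V'}{1+2\eta(V',w)+\eta(V',V')\eta(w,w)}.$$
On the cone the denominator is $\lambda(s+1)>0$, so the map is a conformal diffeomorphism near the cone. Its differential at $p$ is the identity. It sends $(p,U,V)$ to $(p,U,U)$ and preserves $s$, $\omega$ and $n$. Hence it preserves $a$, $\psi$ and $\chi$.

Under a rescaling of the metric by $\Omega^2$, the quantity $(\mathrm D_nF)(n,\partial_\zeta)$ changes by $-3n(\log\Omega)F(n,\partial_\zeta)$, while $\theta$ changes by $2n(\log\Omega)$. So $W$ is preserved as well.

Now let $V=U$, and use polar coordinates about the line through $p$ in direction $U$. Then $\lambda=r$, $\partial_s=2r^2\partial_u$, $\psi=F_{v\zeta}$ and $W=\mathrm D_v\psi+\psi/r$, and $\chi$ is as in (3.1). The first equation in (3.1) gives the first identity in (4.2). The conjugate of the last one reads
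$$\tfrac12\gamma\,\partial_s\bar\chi=\partial_s\bar\partial a+[\bar a,\partial_sa].$$
Integrating from the vertex gives the second identity.

Next multiply the first equation in (3.1) by $r^2$, apply $\mathrm D_v$, and use the second equation. The commutators $[\mathrm D_v,\mathrm D_u]$ and $[\mathrm D_v,\mathrm D_\zeta]$ give
$$r^2\mathrm D_u\mathrm D_v\psi+r\mathrm D_u\psi=\tfrac12\mathrm D_\zeta(\gamma^{-1}\mathrm D_{\bar\zeta}\psi)+\tfrac14[\chi,\psi]+r^2[F_{uv},\psi].$$
Since $4r^2F_{uv}=\chi+\bar\chi$, this is
$$\partial_sW=\mathrm D_\zeta(\gamma^{-1}\mathrm D_{\bar\zeta}\psi)+\psi+[\chi+\tfrac12\bar\chi,\psi].$$

Pair with $Y$ and integrate by parts twice. We have $\bar\partial Y=0$ and $\bar\partial\operatorname{div}Y=-\gamma Y$, so (4.2) gives
$$\gamma^{-1}\mathrm D_{\bar\zeta}\big(\operatorname{div}Y+[a,Y]\big)+Y=Q+\tfrac12[\bar\chi,Y].$$
The two terms containing $\bar\chi$ cancel, by invariance of the scalar product. Thus $\frac{\mathrm d}{\mathrm ds}\oint\langle W,Y\rangle$ is the integrand in (4.3).

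At the vertex $W$ tends to $\frac34F_p(U+\omega,\partial\omega)$. For $F'=F(p)$, its pairing with $Y$ is a positive multiple of
$$\oint\mathbf T(U+\omega,U+\omega)=\tfrac{16\pi}3|F(p)|_U^2.$$
Polarization gives the left side of (4.3). ∎

The formula contains the localized Eardley–Moncrief estimate [5, 15]. We record it in the form we need.

**Lemma 4.3.** *If $|F|+|\mathrm DF|\le M'$ on a ball of radius at most $10$ in $\{t=0\}$, then $|F|\le C(M')$ in its future domain of dependence.*

*Proof.* Let $\mathfrak m(t)$ be the supremum of $|F|$ in the domain at time $t$. Take $U=\partial_t$ and $V=\partial_t/t_p$. Conservation of energy bounds $\partial_\lambda a$ and $\chi/\lambda$ in $L^2(\mathrm d\lambda\,\mathrm d\omega)$. Hence $\|a^*\|_2\lesssim1$, and Hardy's inequality bounds $a^*/\lambda$ in $L^2(\mathrm d\lambda\,\mathrm d\omega)$. Since $|\psi|\lesssim\lambda\mathfrak m$ and $|\mathrm ds|=\lambda^{-2}\mathrm d\lambda$, formula (4.3) gives $\mathfrak m(t)^2\lesssim1+\int_0^t\mathfrak m^2$. Grönwall's inequality finishes the proof. ∎

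### 4.3 Compactness of the Nonlinear Terms

We consider cones satisfying the flux bound
$$\int_0^\infty\hat s^{\,\kappa}\Big(s(1+s)\|\partial_sa\|_2^2+\|\chi\|_2^2\Big)\mathrm ds\le\mathcal E.\tag{4.4}$$
In this subsection constants may depend on $\mathcal E$.

**Lemma 4.4.** *Assume (4.4). Then*
$$\|a^*(s)\|_2^2\lesssim\min(s^{-\kappa},s^{-1}),\qquad\|a(s)\|_4\lesssim\|\chi(s)\|_2+C(s_0)\quad(s\ge s_0>0).\tag{4.5}$$
*For every compact interval $I\subset(0,\infty)$, the forms $a$ arising from all such cones lie in a precompact subset of $L^2(I\times\mathbb S^2)$. The corresponding $Q$ lie in a precompact subset of $L^1(I\times\mathbb S^2)$.*

*Proof.* The first bound is Cauchy–Schwarz. The sphere has no nonzero holomorphic $1$-forms. So the Sobolev inequality, the elliptic estimate for $\bar\partial$ and (4.2) give
$$\|a\|_4\lesssim\|a\|_{W^{1,4/3}}\lesssim\|\chi\|_2+\mathfrak y,\qquad\mathfrak y(s):=\int_s^\infty\|a\|_4\|\partial_sa\|_2.$$
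Therefore
$$\mathfrak y(s)\lesssim\int_s^\infty(\|\chi\|_2+\mathfrak y)\|\partial_sa\|_2.$$
By (4.4), both $\|\partial_sa\|_2$ and $\|\chi\|_2\|\partial_sa\|_2$ have integral at most $C(s_0)$ over $[s_0,\infty)$. Grönwall's inequality gives $\mathfrak y\le C(s_0)$ there, which proves (4.5).

Thus $a$ is bounded in $L^2(I;W^{1,4/3})\cap H^1(I;L^2)$. By the Aubin–Lions lemma it is precompact in $L^2(I;L^2)$, and by interpolation in $C(I;L^2)$.

It remains to treat $P$. The part of its defining integral beyond $s_2$ has $L^1(\mathbb S^2)$ norm $O(s_2^{-1})$. For the rest, suppose that $a_j\to a$ in $C([s_0,s_2];L^2)$ and weakly in $H^1([s_0,s_2];L^2)$. Then
$$\int_s^{s_2}\!\big([\bar a_j,\partial_sa_j]-[\bar a,\partial_sa]\big)=\int_s^{s_2}\!\big([\bar a_j-\bar a,\partial_sa_j]-[\partial_s\bar a,a_j-a]\big)+[\bar a,a_j-a]\Big|_s^{s_2}.$$
The right side tends to zero in $L^1(\mathbb S^2)$, uniformly in $s$. ∎

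The next proposition is the main estimate of the paper.

**Proposition 4.5.** *Given $\mathcal E,\varepsilon>0$, there are constants $C,\delta>0$ and a compact interval $I\subset(0,\infty)$ with the following property. Suppose that a truncated cone satisfies (4.4) and*
$$\big(s(1+s)\big)^{1/2}|\psi|+s(1+s)|\chi|\le N\hat s^{-b/2}.\tag{4.6}$$
*Put $\mathcal B=\|W(0)\|_1+\|\psi(0)\|_{4/3}^2$. Then:*

(i) $|F(p)|_U\le\varepsilon N+C\mathcal B+C$.

(ii) *If $\|a\|_{L^2(I\times\mathbb S^2)}\le\delta$, then $|F(p)|_U\le\varepsilon N+C\mathcal B$.*

*Proof.* We estimate the two nonlinear terms in (4.3). It suffices to obtain a fixed multiple of $\varepsilon$ in place of $\varepsilon$. We first choose an interval $J=[s_0,s_1]$, with $s_0<1<s_1$, outside which the contributions are small. The interval $I$ will be larger than $J$.

*Step 1: the Jacobian structure.* Put
$$\Phi(s)=\int_0^s\chi,\qquad\Theta(s)=\int_0^s[a,\chi],\qquad\Xi=\int_0^{s_1}|\chi|.$$
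By (4.2),
$$\partial\Phi=2\psi(0)-2\psi-\Theta.\tag{4.7}$$
Antisymmetry of the bracket gives
$$2[\chi,\partial\Phi]=\partial_s[\Phi,\partial\Phi]-\partial[\Phi,\chi].$$
Combining these two identities, we find
$$\int_0^{s_1}[\chi,\psi]=\tfrac12\big[\Phi(s_1),\psi(0)+\psi(s_1)+\tfrac12\Theta(s_1)\big]+\tfrac14\partial\int_0^{s_1}[\Phi,\chi]-\tfrac12\int_0^{s_1}[\chi,\Theta].$$
Pair with $Y$ and move $\partial$ onto $Y$. This gives
$$\Big|\int_0^{s_1}\!\!\oint\langle[\chi,\psi],Y\rangle\Big|\lesssim\oint\Xi\,\big(|\psi(0)|+|\psi(s_1)|\big)+\int_0^{s_1}\!\!\oint\big(\Xi|a|+|\Phi|\big)|\chi|.\tag{4.8}$$

*Step 2: the ends of the cone.* From $\|\chi\|_4^2\le\|\chi\|_2\|\chi\|_\infty$, (4.4) and (4.6) we get
$$\int_s^{2s}\|\chi\|_4\lesssim N^{1/2}\min(s^{3\kappa/4},s^{-1/4}).$$
Hence $\|\Xi\|_4\lesssim N^{1/2}$. Also $\|\Xi\|_2\lesssim s_1^{1/2}$ by (4.4). The first term on the right of (4.8) is therefore bounded by a multiple of
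$$N^{1/2}\|\psi(0)\|_{4/3}+Ns_1^{-1/2}\le\varepsilon N+\varepsilon^{-1}\mathcal B+Ns_1^{-1/2}.$$
In the second term, the range $s<s_0$ contributes at most a multiple of
$$\|\Xi\|_4\int_0^{s_0}(1+\|a\|_2)\|\chi\|_4\lesssim Ns_0^{\kappa/4}.$$
Finally, (4.4)–(4.6) give
$$\int_{s_1}^\infty\!\!\oint|\psi|\big(|\chi|+|Q|\big)\lesssim Ns_1^{-1/2},\qquad\int_0^{s_0}\!\!\oint|\psi||Q|\lesssim N\int_0^{s_0}s^{-\frac{1+b}2-\kappa}\,\mathrm ds\lesssim Ns_0^\kappa.$$

Fix $J$ so that $s_0^{\kappa/4}+s_1^{-1/2}\le\varepsilon$. On $J$ we have $|\psi|+|\chi|\le C_JN$. It remains to estimate
$$\mathcal J_1=\Big|\int_J\oint\langle\psi,Q\rangle\Big|,\qquad\mathcal J_2=\int_J\oint\big(\Xi|a|+|\Phi|\big)|\chi|.$$

*Step 3: proof of (i).* By (4.5),
$$\mathcal J_2\lesssim\|\Xi\|_4\int_J(1+\|a\|_4)\|\chi\|_2\le C_JN^{1/2}\le\varepsilon N+C.\tag{4.9}$$

By Lemma 4.4 we can write $Q=Q'+Q''$, where $\|Q''\|_{L^1(J\times\mathbb S^2)}\le\varepsilon/C_J$ and $Q'$ belongs to a fixed finite set of smooth fields. The contribution of $Q''$ to $\mathcal J_1$ is $O(\varepsilon N)$. For $Q'$, take $s_2>s_1$ and insert
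$$\psi(s)=\psi(s_2)+\tfrac12\int_s^{s_2}\big(\partial\chi+[a,\chi]\big).$$
Move $\partial$ onto $Q'$ and use (4.4)–(4.6). The contribution is at most $C'N/s_2+C(s_2)$, where $C'$ is independent of $s_2$. Taking $s_2$ large proves (i).

*Step 4: proof of (ii).* Let $I=[s_{-1},s_2]\supset J$. We choose $s_{-1}$, then $s_2$, then $\delta\le1$. Splitting the integral defining $P$ at $s_2$ gives
$$\|P(s)\|_1\le C_I\delta+Cs_2^{-1}\qquad(s\in I).\tag{4.10}$$
Thus $\|Q\|_{L^1(J\times\mathbb S^2)}$ can be made as small as we wish, and $\mathcal J_1\le\varepsilon N$.

By (4.9), we have $\mathcal J_2\le\varepsilon N$ once $N$ exceeds some $N_1=N_1(\varepsilon,J)$. So suppose that $N\le N_1$. Hölder's inequality gives
$$\mathcal J_2\le C_JN\Big(\delta+\sup_{s\in J}\|\Phi(s)\|_1\Big).$$
By (4.4), $\|\Phi(s_{-1})\|_1\lesssim s_{-1}^{(1-\kappa)/2}$. Fix $s_{-1}$ so that this norm is below $\varepsilon/C_J$.

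For $s\in J$ put $\Phi'=\Phi(s)-\Phi(s_{-1})$. It is bounded in $L^2$, and (4.5)–(4.7) bound $\partial\Phi'$ in $L^{4/3}$. Therefore
$$\|\Phi'\|_{W^{1,4/3}}\le C(N_1,s_{-1},J).$$
On the other hand, the second identity in (4.2) and (4.10) give
$$\|\Phi'\|_{(C^1)^*}\le C_I\delta+C_Js_2^{-1}.$$
The embedding $W^{1,4/3}\subset L^1$ is compact. By Ehrling's lemma, $\|\Phi'\|_1\le\varepsilon/C_J$ for $s_2$ large and $\delta$ small. This proves (ii). ∎

### 4.4 Cones Approaching Null Infinity

We now attach a truncated cone to a point $p$ with $u_p\ne0$ and $t_p>0$. Dilate and rotate so that $R(p)=1$ and $p$ lies over the non-negative $x^1$-axis. The *adapted cone* of $p$ is defined by
$$U=X(p)=\cosh\tau_p\,\partial_t+\sinh\tau_p\,\partial_1,\qquad V=\begin{cases}\partial_t/t_p&\text{in the exterior},\\2U&\text{in the interior}.\end{cases}$$
Its base lies on $\{t=0\}$ in the first case and on $\{u=0\}$ in the second. In both cases $|F(p)|_U=f(p)$.

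Let $z\in[-1,1]$ be the component of $\ell-U$ along the unit vector $\sinh\tau_p\,\partial_t+\cosh\tau_p\,\partial_1$. Then
$$\eta(\ell,\partial_t)=\cosh\tau_p+z\sinh\tau_p.$$

Consider a sequence of solutions $A_j$ and normalized points $p_j$ with $\tau_j=\tau(p_j)\to\infty$. We assume that the points all lie in the exterior or all lie in the interior. In the polar coordinates $(u,v,\zeta)$ about the origin, with $\zeta=0$ on the positive $x^1$-axis, set
$$(\tilde u,\tilde v,Z)=(\mathrm e^{\tau_j}u,\ \mathrm e^{-\tau_j}v,\ \mathrm e^{\tau_j}\zeta).$$
The ranges of these coordinates exhaust $\mathcal Q\times\mathbb C$, where $\mathcal Q$ is the quadrant $\{\pm\tilde u>0,\ \tilde v>0\}$.

**Lemma 4.6.** *Suppose that the adapted cones satisfy (4.4) uniformly, and that $f_j$ is uniformly bounded in the region containing $p_j$. Suppose also that, for every compact $\mathcal K\subset\mathcal Q$ and every $L\ge1$,*
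$$\int_{\mathcal K\times\{|Z|\le L\}}\!\big(|\rho_j|^2+|\sigma_j|^2\big)\,\mathrm{dv}\to0,\qquad\limsup_j\int_{\mathcal K\times\{|Z|\le L\}}\!f_j^2\,\mathrm{dv}\le C_{\mathcal K}L,\tag{4.11}$$
*where $\mathrm{dv}$ is the spacetime volume. Then $a_j\to0$ in $L^2(I\times\mathbb S^2)$ for every compact $I\subset(0,\infty)$.*

*Proof.* Introduce the boosted Cartesian coordinates $w^0\pm w^1=\mathrm e^{\mp\tau_j}(t\pm x^1)$ and $w^2+iw^3=x^2+ix^3$. We have
$$(t+x^1,\ t-x^1,\ x^2+ix^3)=\frac{\big(v+u|\zeta|^2,\ u+v|\zeta|^2,\ (v-u)\zeta\big)}{1+|\zeta|^2}.$$
So the coordinate changes converge smoothly on compact sets to
$$(w^0+w^1,\ w^0-w^1,\ w^2+iw^3)=(\tilde v,\ \tilde u+\tilde v|Z|^2,\ \tilde vZ).$$
This is a diffeomorphism from $\mathcal Q\times\mathbb C$ onto $\mathcal O=\{w^0+w^1>0,\ \pm\eta(w,w)>0\}$. On compact sets, the size of $F_j$ in the coordinates $(\tilde u,\tilde v,Z)$ is comparable to $f_j$.

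We use Uhlenbeck's weak compactness theorem [16], in its form for a manifold exhausted by compact deformation retracts [17]. It states that, in dimension four, connections whose curvatures are locally bounded in $L^q$, with $2<q<\infty$, have a subsequence converging weakly in $W^{1,q}_{\rm loc}$ after $W^{2,q}_{\rm loc}$ gauge transformations. Take $q>4$. Along a subsequence, $A_j$ then converges locally uniformly to a connection $A$, and the curvatures converge weakly.

By (4.11), the limit has $F_{\tilde u\tilde v}=F_{Z\bar Z}=0$. Passing to the limit in the two equations for $\chi$ in (3.1) gives
$$\mathrm D_{\bar Z}F_{\tilde vZ}=\mathrm D_{\bar Z}F_{\tilde uZ}=0.$$
On almost every $Z$-plane, $A$ is thus a flat $W^{1,q}_{\rm loc}$ connection, and these two components are entire functions in a parallel frame. For every disc $\Delta\subset\mathbb C$, the mean value inequality and (4.11) give
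$$\int_{\mathcal K\times\Delta}|F|^2\le C_{\mathcal K,\Delta}L^{-1}$$
for all large $L$. Hence $A$ is flat. Since $\mathcal Q\times\mathbb C$ is contractible, a further $C^1$ gauge transformation makes $A_j\to0$ locally uniformly.

In the coordinates $w$, the parametrized cones $\{s\ge s_0\}$ converge smoothly and stay in a compact subset of $\mathcal O$. Indeed, in the interior they do not depend on $j$. In the exterior the limit has $\lambda^{-1}=s+1+z$, $w^0+w^1=\lambda s$ and $-\eta(w,w)=\lambda(s+1-z)$.

The parallel transports $g_j(s,\omega)$ from the vertex therefore tend to the identity, uniformly on $I\times\mathbb S^2$. On the cone,
$$\partial g_j=g_ja_j-A_j(\partial_\zeta)g_j,$$
and $a_j$ is bounded in $L^2$. It follows that $a_j\to0$ in distributions. By Lemma 4.4 the convergence is strong. The argument applies to every subsequence, so the whole sequence converges. ∎

## 5 The Exterior Region

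We now assume (2.3). With $y=\log R$, the exterior metric is
$$\eta=R^2\big(\mathrm d\tau^2-\mathrm dy^2-\Gamma^2\mathfrak s_2\big),\tag{5.1}$$
where $\mathfrak s_2$ is the round metric. Also $\eta(X,\cdot)=R^2\mathrm d\tau$. The $X$-flux through a level set of $\tau$ is $\int\oint f^2\Gamma^2\,\mathrm dy$.

### 5.1 Conservation of Energy

The fields $\partial_t$ and $K=u^2\partial_u+v^2\partial_v$ are causal and conformal Killing. By (2.3), the fluxes through any achronal hypersurface satisfy
$$\partial_t\text{-flux in }\{u\le-u_0\}\lesssim u_0^{-1},\qquad K\text{-flux in }\{v\le v_0\}\lesssim v_0.\tag{5.2}$$
On a *dyadic box* $\{u_0\le-u\le2u_0,\ v_0/2\le v\le v_0\}$ we have $X\preceq2u_0\partial_t+2v_0^{-1}K$. Hence
$$X\text{-flux in any dyadic box}\lesssim1.\tag{5.3}$$
Applying (5.2) to the level sets of $u$ and of $v$, and integrating, we also get
$$\int_{\{u_0\le-u\le2u_0\}}\big(|\rho|^2+|\sigma|^2\big)\mathrm{dv}+\int_{\{u<0,\ v_0/2\le v\le v_0\}}\big(|\rho|^2+|\sigma|^2\big)\mathrm{dv}\lesssim1.\tag{5.4}$$

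**Lemma 5.1.** *Let $p$ be an exterior point with $\tau_p\ge1$. Its adapted cone satisfies (4.4) with $\mathcal E\lesssim1$, and $\mathcal B\lesssim\Gamma_p^{-1}$. If $f\le N(\Gamma_p/\Gamma)^b$ on the cone, then (4.6) holds with $CN$ in place of $N$.*

*Proof.* Put
$$c=\coth\tau_p\in(1,2),\qquad m=\big((s+c)^2-z^2\big)^{1/2},\qquad h=\Gamma/\Gamma_p\le1.$$
Since $\eta(p,p)=-1$ and $\eta(p,\ell)=-z$, we find on the cone that
$$\lambda^{-1}=s+c+z,\qquad R=\lambda m,\qquad t=\lambda s\sinh\tau_p,\qquad\sinh\tau=\frac sm\sinh\tau_p.$$
Thus $h\simeq\max(s/m,\Gamma_p^{-1})$. Also $m^2\ge s+\Gamma_p^{-2}$, so
$$\frac sm\lesssim h\lesssim\frac m{1+s}.$$
Differentiating the formula for $\sinh\tau$ gives
$$\tau_s:=\partial_s\tau=\tanh\tau\;\frac{cs+c^2-z^2}{sm^2}\simeq\frac{\tanh\tau}{s(1+s)}\simeq\frac1{(1+s)mh}.$$

The part of $X/R$ tangent to a cut has length $m|\nabla_\omega\tau|\le\sqrt{1-z^2}/m\le1$. We may therefore apply (3.3) with $\mu=R\lambda^{-2}\tau_s$. With (4.1), this gives
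$$f\gtrsim m^3\tau_s|\psi|+m^2|\chi|\simeq\frac{m^2|\psi|}{(1+s)h}+m^2|\chi|,\tag{5.5}$$
$$\lambda^4\mathbf T(X,\ell)\simeq m^2\tau_s|\chi|^2+\tau_s^{-1}|\partial_sa|^2\gtrsim|\chi|^2+s(1+s)|\partial_sa|^2.\tag{5.6}$$

Suppose that $f\le Nh^{-b}$. For $s\ge1$, (4.6) follows at once from (5.5). For $s\le1$,
$$|\psi|\lesssim Nh^{1-b}m^{-2}\lesssim Ns^{-(1+b)/2},\qquad|\chi|\lesssim Ns^{-b}m^{b-2}\lesssim Ns^{-1-b/2}.$$

On the cone, $|u|\ge|u_p|$ and $v\le v_p$. For $s_0\le1$ we have $h\gtrsim s_0$ on $\{s\ge s_0\}$, so this part of the cone meets $O(\log^2(2/s_0))$ dyadic boxes. Summing (5.3) and (5.6) over dyadic $s_0$, with weight $s_0^\kappa$, proves (4.4).

The base is a Euclidean sphere of radius $t_p$ in $\{t=0\}$. Let $\nu$ be its outward normal. On the base,
$$n=\frac\lambda{t_p}(\partial_t+\nu),\qquad\theta=\frac{2\lambda}{t_p^2},\qquad r=\lambda m\lesssim t_p.$$
So (2.4) gives
$$|\psi(0)|\lesssim\Gamma_p^{-1}m^{-2},\qquad|W(0)|\lesssim\Gamma_p^{-2}m^{-3},\qquad m^2\simeq\Gamma_p^{-2}+1-|z|.$$
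Integration in $z$ yields $\mathcal B\lesssim\Gamma_p^{-1}$. ∎

### 5.2 From Boundedness to Decay

**Proposition 5.2.** *In the exterior, $f\lesssim\Gamma^{-b}$.*

*Proof. Step 1: $f$ is bounded.* If $\tau_p\le1$, then $f(p)\lesssim1$ by scaling, (2.4) and Lemma 4.3. Let $N<\infty$ be the supremum of $f$ over $\{u<0,\ v\le v_0\}$. This region contains the adapted cones of its points. Lemma 5.1 and Proposition 4.5(i) give $N\le\frac12N+C$, uniformly in $v_0$.

*Step 2: $f$ is small where $\rho$ and $\sigma$ are small.* We claim that for every $\varepsilon>0$ there is $H=H(\varepsilon,M)$ such that $f(q)\le\varepsilon$ whenever
$$\tau(q)\ge H,\qquad\int_{\{|\log(u/u_q)|\le H,\ |\log(v/v_q)|\le H\}}\big(|\rho|^2+|\sigma|^2\big)\,\mathrm{dv}\le H^{-1}.$$
If not, choose for each $H=j$ a solution satisfying (2.3) and a point $q_j$ at which the claim fails. The first condition in (4.11) holds by construction. The second follows by integrating (5.3) over level sets of $\tau$. So Lemma 4.6 applies. Proposition 4.5(ii), Lemma 5.1 and Step 1 then give $f_j(q_j)\to0$, a contradiction.

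*Step 3: the flux near the vertex is small.* We claim that, given $I$ and $\delta$, we have $\|a\|_{L^2(I\times\mathbb S^2)}\le\delta$ once $\tau_p$ exceeds a threshold depending only on $I$, $\delta$ and $M$.

Fix $L\ge1$ and $\varepsilon>0$, and take $H$ from Step 2. By (5.4), the integral of $|\rho|^2+|\sigma|^2$ over the exterior part of $\{\mathrm e^{-L-H}\le v/v_p\le\mathrm e^H\}$ is $O(L+H)$. Divide this region into slabs of width $2H$ in $\tau$. By the pigeonhole principle and Step 2, there is $\tau_1\le C(L,H,M)$ such that
$$f\le\varepsilon\quad\text{on }\{\tau=\tau_1,\ \mathrm e^{-L}v_p\le v\le v_p\}.$$

Consider the flux of $K/v_p$ through $\{\tau=\tau_1\}\cap J^-(p)$. The part with $v\le\mathrm e^{-L}v_p$ contributes $O(\mathrm e^{-L})$, by (5.2). On the remaining part, $K/v_p\preceq X$ and $y$ ranges over an interval of length $L$. By (5.1), this part lies within angular distance $\int_{\tau_1}^\infty\Gamma^{-1}\mathrm d\tau\lesssim\Gamma(\tau_1)^{-1}$ of $p$. It therefore contributes $O(L\varepsilon^2)$.

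By conservation, the flux of $K/v_p$ through the part $\{\tau\ge\tau_1\}$ of the cone is $O(\mathrm e^{-L}+L\varepsilon^2)$. The same argument applies to $|u_p|\partial_t$, using the range $|u_p|\le|u|\le\mathrm e^L|u_p|$ and another level $\tau_2\le C(L,H,M)$.

On the part $\{s\ge\min I\}$ of the cone,
$$\tau\ge\tau_p-C_I,\qquad X\preceq C_I\big(|u_p|\partial_t+K/v_p\big).$$
So for large $\tau_p$, (5.6) gives
$$\|a\|_{L^2(I\times\mathbb S^2)}^2\le C_I(\mathrm e^{-L}+L\varepsilon^2).$$
Choose $L$ large and then $\varepsilon$ small.

*Step 4: decay.* Let $N<\infty$ now be the supremum of $\Gamma^bf$ over $\{u<0,\ v\le v_0\}$. For $\tau_p$ above a threshold depending only on $M$, Step 3, Lemma 5.1 and Proposition 4.5(ii) give
$$f(p)\le\tfrac12N\Gamma_p^{-b}+C\Gamma_p^{-1}.$$
Below the threshold, $\Gamma_p^bf(p)\lesssim1$ by Step 1. Hence $N\lesssim1$. ∎

### 5.3 Energy Estimates

The next lemma improves the exponent $b$ to $1$. Its polynomial dependence on the data will be needed in Section 7.

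**Lemma 5.3.** *Let $\Lambda\ge1$. Suppose that (2.3) holds with $\Lambda$ in place of $M$, and that $f\le\Lambda\Gamma^{-b}$ in the exterior. Then in the exterior*
$$\Gamma f+\big|v\mathrm D_v(vF_{v\zeta})\big|+|u|^{3/4}v^{5/4}|\mathrm D_vF_{u\zeta}|\le C\Lambda^{16},$$
*where $C$ depends only on $\mathrm G$.*

*Proof.* In polar coordinates about the origin, put
$$\Psi=(\varphi_+,\varphi_0,\varphi_-)=\Big(vF_{v\zeta},\ \frac\chi{2\Gamma},\ |u|F_{u\bar\zeta}\Big).$$
Then $|\Psi|\simeq\Gamma f\le\Lambda\Gamma^{1/32}$, and (3.1) becomes
$$\begin{gathered}(\mathrm D_\tau-\mathrm D_y)\varphi_+=-\Gamma^{-1}\mathrm D_\zeta\varphi_0,\qquad(\mathrm D_\tau+\mathrm D_y)\varphi_-=\Gamma^{-1}\mathrm D_{\bar\zeta}\varphi_0,\\(\mathrm D_\tau+\tanh\tau)\varphi_0=\Gamma^{-1}\gamma^{-1}\big(\mathrm D_\zeta\varphi_--\mathrm D_{\bar\zeta}\varphi_+\big).\end{gathered}\tag{5.7}$$
This is a symmetric hyperbolic system on the fixed cylinder $\mathbb R_y\times\mathbb S^2$. Its angular part is skew-adjoint, and the term $\tanh\tau$ is dissipative.

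Let $\mathcal D$ be the gauge covariant derivative on the cylinder. Commuting (5.7) with $\mathcal D$ produces the curvature of $\mathbb S^2$ and the components
$$F_{\tau\zeta}=\varphi_++\bar\varphi_-,\qquad F_{y\zeta}=\varphi_+-\bar\varphi_-,$$
$$F_{\tau y}=\Gamma^{-1}(\varphi_0+\bar\varphi_0),\qquad\Gamma^{-1}\gamma^{-1}F_{\zeta\bar\zeta}=\varphi_0-\bar\varphi_0.$$
Thus $\mathcal D^k\Psi$ satisfies (5.7) with a source bounded by a multiple of
$$\sum_{j<k}|\mathcal D^j\Psi|+\sum_{i+j=k-1}|\mathcal D^i\Psi||\mathcal D^j\Psi|.$$

Define
$$\mathcal E_k(\tau)=\sum_{j\le k}\sup_{y_0}\big\|\mathrm e^{-|y-y_0|/32}\,\mathcal D^j\Psi\big\|_{L^2(\mathbb R\times\mathbb S^2)}.$$
This is equivalent to the uniformly local $H^k$ norm. By hypothesis, $\mathcal E_4(0)\lesssim\Lambda$ and $\mathcal E_0\lesssim\Lambda\mathrm e^{\tau/32}$.

Estimate the products in $L^\infty\times L^2$ if one factor is undifferentiated. Otherwise use $L^4\times L^4$, with the Kato and Sobolev inequalities. Apply the energy inequality on $\{|y|\le y_1-\tau\}$ and let $y_1\to\infty$. For $1\le k\le4$ we obtain
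$$\mathcal E_k(\tau)\lesssim\Lambda\mathrm e^{\tau/32}+\int_0^\tau\mathrm e^{(\tau-\tau')/32}\big(\Lambda\mathrm e^{\tau'/32}\mathcal E_{k-1}+\mathcal E_{k-1}^2\big)\,\mathrm d\tau'.$$
By induction, $\mathcal E_k\lesssim(\Lambda\mathrm e^{\tau/32})^{2^k}$. Sobolev embedding now gives
$$|\mathcal D^j\Psi|\lesssim\Lambda^{16}\Gamma^{1/2}\qquad(j\le2).$$

Inserting this into (5.7), we find
$$|(\mathrm D_\tau\mp\mathrm D_y)\varphi_\pm|+|(\mathrm D_\tau-\mathrm D_y)\mathrm D_y\varphi_+|+|(\mathrm D_\tau+\tanh\tau)\varphi_0|\lesssim\Lambda^{16}\Gamma^{-1/2}.$$
Here we used that the commutator $[F_{\tau y},\varphi_+]$ is $O(\Lambda^2\Gamma^{-15/16})$. The right side is integrable in $\tau$, so $|\Psi|+|\mathrm D_y\varphi_+|\lesssim\Lambda^{16}$. Since $2v\partial_v=\partial_\tau+\partial_y$, the lemma follows. ∎

Combining Proposition 5.2 with Lemma 5.3, and letting $u\to0$, we obtain the following.

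**Theorem 5.4.** *Assume (2.3). Then $f\lesssim\Gamma^{-1}$ in the exterior. On the cone $\{u=0,\ t>0\}$, every unit spacelike vector $e$ tangent to that cone satisfies*
$$|F(X,e)|+|(\mathrm D_XF)(X,e)|\lesssim t^{-1}.\tag{5.8}$$

## 6 The Interior Region

In the interior $X$ is the scaling vector field. The only information we use about the data is (5.8).

### 6.1 Energy Estimates

We use a fractional Morawetz field, as in [11]:
$$X_\kappa=u^{1+\kappa}\partial_u+v^{1+\kappa}\partial_v\succeq u^\kappa X.$$
A direct computation gives
$$\nabla^a(\mathbf T_{ab}X_\kappa^b)=-\mathfrak d\,\big(|\rho|^2+|\sigma|^2\big),\qquad\mathfrak d=\frac{v^{1+\kappa}-u^{1+\kappa}}{v-u}-\frac{1+\kappa}2(u^\kappa+v^\kappa).$$
Concavity of $u\mapsto u^\kappa$ shows that $\mathfrak d\ge0$. When $u/v$ is small, $\mathfrak d\simeq v^\kappa$.

**Lemma 6.1.** *Let $p$ be an interior point. The $X_\kappa$-flux through any achronal hypersurface in $J^-(p)\cap\{u\ge0\}$ is $O(u_p^\kappa)$. So is the integral of $\mathfrak d\,(|\rho|^2+|\sigma|^2)$ over that region.*

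*Proof.* It suffices to bound the flux through $\{u=0\}\cap J^-(p)$. Consider a point of this set at time $t$, making angle $\vartheta$ with the spatial direction of $p$. The causal relation to $p$ gives
$$u_pv_p\ge2t(t_p-r_p\cos\vartheta)\ge\tfrac12t\,v_p(1-\cos\vartheta).$$
The solid angle available at time $t$ is thus $O(\min(1,u_p/t))$. On $\{u=0\}$ the flux involves only $\alpha$, and $|\alpha|\lesssim t^{-2}$ by (5.8). So the flux is bounded by a multiple of
$$\int_0^\infty t^{\kappa-1}\min(1,u_p/t)\,\mathrm dt\lesssim u_p^\kappa.\qquad∎$$

On the adapted cone of $p$ we have
$$\lambda=(s+2)^{-1},\qquad X=\tfrac12(n+s\lambda\ell),\qquad R^2=s\lambda\simeq\hat s.$$
Write $R=\mathrm e^{-\beta}$. Then $s(s+2)=|\mathrm ds/\mathrm d\beta|=\sinh^{-2}\beta$, and (4.1) gives
$$f\simeq\frac{|\psi|}{\sinh\beta}+\frac{|\chi|}{\sinh^2\beta}+\frac{|\partial_\beta a|}{\sinh\beta},\qquad\lambda^4\mathbf T(X,\ell)\simeq|\chi|^2+s(1+s)|\partial_sa|^2.\tag{6.1}$$
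Moreover,
$$\Gamma=t/R=\cosh\tau_p\cosh\beta-z\sinh\tau_p\sinh\beta\ge R\,\Gamma_p.\tag{6.2}$$

**Lemma 6.2.** *The adapted cone of an interior point satisfies (4.4) with $\mathcal E\lesssim1$. On its base,*
$$|\psi(0)|+|W(0)|\lesssim(\cosh\tau_p-z\sinh\tau_p)^{-1},\tag{6.3}$$
*and $\mathcal B\lesssim(1+\tau_p)\Gamma_p^{-1}$. If either $f\le N$ or $f\le N(\Gamma_p/\Gamma)^b$ on the cone, then (4.6) holds with $CN$ in place of $N$.*

*Proof.* On the cone $v\le v_p$, so $u\ge R^2u_p$ and $X_\kappa\succeq u_p^\kappa R^{2\kappa}X$. Lemma 6.1 and (6.1) now give (4.4).

On the base, $n=2X$, $\theta=4$ and $2t=\cosh\tau_p-z\sinh\tau_p$. So (6.3) follows from (5.8). Integrating in $z$ gives
$$\|W(0)\|_1\lesssim(1+\tau_p)\Gamma_p^{-1},\qquad\|\psi(0)\|_{4/3}^2\lesssim\Gamma_p^{-1}.$$

By (6.2), either hypothesis on $f$ implies $f\lesssim N\hat s^{-b/2}$. Then (6.1) gives (4.6). ∎

### 6.2 Decay

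**Proposition 6.3.** *In the interior, $f\lesssim\Gamma^{-b}$.*

*Proof.* Apply Proposition 4.5(i) and Lemma 6.2 to the supremum of $f$ over $\{u>0,\ v\le v_0\}$. As before, this gives $f\lesssim1$.

Next take any sequence of solutions satisfying (2.3), and normalized interior points $p_j$ with $\tau_j\to\infty$. We verify (4.11). On $\mathcal K\times\{|Z|\le L\}$,
$$t-x^1\le u+v|\zeta|^2\le C_{\mathcal K}L^2u(p_j).$$
This set therefore lies in the past of a point $p'$ over the positive $x^1$-axis, with $u(p')=2C_{\mathcal K}L^2u(p_j)$ and $v(p')$ sufficiently large.

Apply Lemma 6.1 at $p'$. For large $j$, the spacetime bound shows that the first integral in (4.11) is $O_{\mathcal K}(L^{2\kappa}\mathrm e^{-2\kappa\tau_j})$. The fluxes through the hyperboloids $\{R=\text{const}\}$ show that the second is $O_{\mathcal K}(L^{2\kappa})$.

Lemma 4.6 thus applies to every such sequence. Consequently the smallness hypothesis of Proposition 4.5(ii) holds once $\tau_p$ exceeds a threshold depending only on $M$ and $\varepsilon$.

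Let $N<\infty$ be the supremum of $\Gamma^bf$ over $\{u>0,\ v\le v_0\}$. Use part (ii) above the threshold and part (i) below it. Since $\mathcal B\lesssim\Gamma_p^{-b}$, we get $N\le\frac12N+C$. ∎

**Theorem 6.4.** *Assume (2.3). In the interior,*
$$|\alpha|\lesssim v^{-2},\qquad|\rho|+|\sigma|\lesssim u^{-1/2}v^{-3/2},\qquad|\underline\alpha|\lesssim\frac{1+\log(v/u)}{uv}.$$

*Proof.* We insert Proposition 6.3 into (4.3). By (6.2), $|\partial_\beta\log\Gamma|\le1$. Since $b<1$, (6.1) then gives
$$|\psi|\lesssim\Gamma^{-b}\sinh\beta,\qquad|\chi|\lesssim\Gamma^{-b}\sinh^2\beta,\qquad a^*\lesssim\Gamma^{-b}\min(\beta,1)\sinh\beta.$$
Integrating (6.2) in $z$, and using $2b>1$, we get
$$\oint\Gamma^{-2b}\lesssim\mathrm e^{-\tau_p-\beta}\,\mathrm e^{-(2b-1)|\tau_p-\beta|}.$$
The nonlinear terms in (4.3) are therefore bounded by a multiple of
$$\int_0^\infty\mathrm e^\beta\oint\Gamma^{-2b}\,\mathrm d\beta\lesssim\Gamma_p^{-1}.$$

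By (6.3), the base term is $O((1+\tau_p)\Gamma_p^{-1})$. In view of (3.2), this proves the estimate for $\underline\alpha$.

For the other components, restrict to test forms $F'$ with $\underline\alpha(F')=0$. The null decomposition is orthogonal for $\langle\cdot,\cdot\rangle_U$, so these test forms detect $\alpha$, $\rho$ and $\sigma$. At $z=1$ the vector $U+\omega$ is parallel to $\partial_u$, so $Y$ vanishes there. Hence $|Y|\lesssim(1-z)^{1/2}$, and by (6.3) the base term is $O(\Gamma_p^{-1})$. ∎

## 7 Asymptotics

### 7.1 Pointwise Decay

**Theorem 7.1.** *Let $\mathrm G$ be a compact Lie group, and let $A$ be a smooth Yang–Mills field on Minkowski space whose data satisfy (2.2). There is a constant $C$, depending only on $M$ and $\mathrm G$, such that for $t\ge0$*
$$|\alpha|\le\frac C{\langle v\rangle^2},\qquad|\rho|+|\sigma|\le\frac C{\langle u\rangle^{1/2}\langle v\rangle^{3/2}},\qquad|\underline\alpha|\le C\,\frac{1+\mathbf 1_{u\ge1}\log\min(u,v/u)}{\langle u\rangle\langle v\rangle}.$$
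*In particular $\|F(t)\|_{L^\infty}\lesssim\langle t\rangle^{-1}$, and $|F|\lesssim_\varepsilon\langle t\rangle^{-2}$ in $\{r\le(1-\varepsilon)t\}$.*

*Proof.* For $t\le2$ we have $|F|\lesssim\langle r\rangle^{-2}$. This follows from Theorem 5.4 when $r\ge3$ and from Lemma 4.3 when $r\le3$. By Lemma A.1, the data at $t=2$ satisfy (2.2) with a constant $C(M)$.

Theorem 5.4, with the origin moved to $(2,0)$, now covers $\{t\ge2,\ u\le1\}$. Theorem 6.4 covers $\{u\ge1\}$. This proves the theorem with $\log(v/u)$ in place of $\log\min(u,v/u)$. In particular, the hypothesis of Lemma A.1 holds for all times.

Fix $u_0\ge1$ and put $T=2u_0$. Move the origin to $(T,0)$, and mark the new quantities by primes. In the new exterior,
$$v'\le v,\qquad|u'|\lesssim T\langle u\rangle,\qquad\text{and}\qquad v\lesssim T\Gamma'^2\ \text{ where }u\ge1.$$
The estimates just proved and (3.2) give $\Gamma'f'\lesssim T(\log T+\tau')$. By Lemma A.1, the hypotheses of Lemma 5.3 hold with $\Lambda$ polynomial in $T$. Hence, for an absolute constant $C_2$,
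$$|\mathrm D_vF_{u\zeta}|\lesssim u_0^{C_2}v^{-5/4}\qquad\text{on }\{u=u_0,\ v\ge4u_0\}.\tag{7.1}$$

Let $v_*=(2u_0)^{4C_2+4}$. For $v\le v_*$ we have $\log(v/u_0)\lesssim1+\log u_0$, so the required bound already holds. For $v\ge v_*$, integrate (7.1) from $v_*$ to get
$$r|\underline\alpha|\simeq|F_{u\zeta}|\lesssim\frac{1+\log u_0}{u_0}+u_0^{C_2}v_*^{-1/4}\lesssim\frac{1+\log u_0}{u_0}.\qquad∎$$

### 7.2 The Radiation Field

**Corollary 7.2.** *Assume (2.2), and choose a gauge on $\{r\ge1\}$ in which $A_v=0$. Then the limit*
$$\mathcal N(u,\omega)=\lim_{v\to\infty}\tfrac12r\underline\alpha$$
*exists locally uniformly on $\mathbb R\times\mathbb S^2$. It satisfies $|\mathcal N|\lesssim\langle u\rangle^{-1}(1+\mathbf 1_{u\ge1}\log u)$, and*
$$\int_{\mathbb R}\oint|\mathcal N|^2\,\mathrm du=\frac12\int_{\{t=0\}}\big(|\mathbf E|^2+|\mathbf B|^2\big)\,\mathrm d^3x.$$

*Proof.* We have $\partial_vF_{u\zeta}=O(v^{-5/4})$ locally uniformly in $u$. For $u\ge1$ this is (7.1), and for $u\le1$ it is Lemma 5.3 with origin $(2,0)$. So the limit exists, and Theorem 7.1 gives the bound.

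The energy density is $\frac14(|\alpha|^2+|\underline\alpha|^2)+\frac12(|\rho|^2+|\sigma|^2)$. By Theorem 7.1, the components $\alpha$, $\rho$ and $\sigma$ contribute $O(t^{-1}\log t)$ to the conserved energy as $t\to\infty$. Also $r^2|\underline\alpha|^2\lesssim\langle u\rangle^{-2}\log^2(2+|u|)$. The identity follows by dominated convergence. ∎

**Remark 7.3.** The rates $t^{-1}$ and $t^{-2}$ in Theorem 7.1, and the power $\langle u\rangle^{-1}$ in Corollary 7.2, cannot be improved. Put
$$g(s)=s\log\langle s\rangle,\qquad\varphi=\frac{g(v)-g(u)}{2r},\qquad A_0=0,\qquad\mathbf A=\xi\operatorname{curl}(\varphi\,\partial_3),$$
with $\xi\in\mathfrak g$ of unit length. This is an abelian solution satisfying (2.2). On the axis $|\mathbf B|=\frac23|g'''(t)|\sim\frac23t^{-2}$. Its radiation field is proportional to $g''(u)\sim u^{-1}$.

We do not know whether the logarithm in the bound for $\underline\alpha$ is necessary, and we do not claim that the rate for $\rho$ and $\sigma$ near null infinity is optimal. Because the proof uses compactness, it gives no explicit dependence of $C$ on $M$.

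## A Polynomial Bounds on Time Slices

**Lemma A.1.** *Assume (2.2), and suppose that $|F|\le C_0(1+(r-t)_+)^{-2}$ for $0\le t\le T$. Then the data at time $T$ satisfy (2.2) with $M$ replaced by $C(M,C_0)(1+T)^{C_1}$, where $C_1$ is an absolute constant.*

*Proof.* The pair $(\mathbf D^k\mathbf E,\mathbf D^k\mathbf B)$ satisfies the gauge covariant Maxwell evolution equations, with a source bounded by a multiple of $\sum_{i+j=k-1}|\mathbf D^iF||\mathbf D^jF|$. Put
$$\mathcal F_k(t)=\sum_{j\le k}\sup_{\varrho\in\mathbb R}\,(1+\varrho_+)^{j+1/2}\|\mathbf D^jF(t)\|_{L^2(r\ge\varrho+t)}.$$
Conservation of energy gives $\mathcal F_0\le M$.

If one factor in the source is undifferentiated, we use the pointwise hypothesis. Otherwise we apply
$$\|h\|_{L^4}\lesssim\|h\|_{L^2}^{1/4}\|\mathbf Dh\|_{L^2}^{3/4}$$
to both factors. By Kato's inequality and scaling, this holds uniformly on $\mathbb R^3$ and on exteriors of balls. The $L^2(r\ge\varrho+t)$ norm of the source is thus at most a multiple of
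$$(1+\varrho_+)^{-k-3/2}\big(C_0\mathcal F_{k-1}+\mathcal F_{k-1}^2\big).$$

The energy inequality on $\{r\ge\varrho+t\}$ gives
$$\mathcal F_k(t)\lesssim M+\int_0^t\big(C_0\mathcal F_{k-1}+\mathcal F_{k-1}^2\big).$$
By induction $\mathcal F_4$ grows at most polynomially. Since $1+\varrho\le(1+T)(1+(\varrho-T)_+)$ for $\varrho\ge0$, the lemma follows. ∎
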